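\documentclass[reqno,10pt]{amsart}

\usepackage{amssymb}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{MainTheorem}{Theorem}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Hk}{\mathcal{H}^k}

\title{Allard's rectifiability theorem in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Mathematics subject classification}: 49Q15, 52A21, 53C60.}

\begin{document}

\begin{abstract}
We prove that Allard's rectifiability theorem holds in all dimensions and codimensions in strictly convex normed spaces, and on reversible Finsler manifolds, if area is measured by the inscribed Riemannian volume. We also show that the theorem fails for the Hausdorff measure and for the Holmes-Thompson volume as soon as the dimension and the codimension are at least two.
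\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A {\it $k$-varifold} is a measure on the space of pairs consisting of a point and a $k$-dimensional tangent plane. Limits of minimal submanifolds are objects of this kind. Allard's rectifiability theorem \cite{allard72} recovers a surface from such a limit: in Euclidean space, a varifold with locally bounded first variation is rectifiable where its density is positive. Allard's proof rests on the monotonicity formula, which is special to the Euclidean area \cite{allard74}.

De Philippis, De Rosa and Ghiraldin \cite{ddg} showed that the theorem holds for an anisotropic area of class $C^1$ precisely if its integrand satisfies the {\it atomic condition}. For curves and hypersurfaces this condition is strict convexity. In the remaining dimensions it is hard to verify, and it does not follow from convexity; see \cite{derosa_lectures, jkl}. The first non-Euclidean examples, found by De Rosa and Tione \cite{derosa_tione}, are the integrands in a $C^2$-neighborhood of the Euclidean one. Recently De Rosa, Firester and Tsiamis \cite{dft} added certain $\ell^q$-anisotropies and certain axisymmetric integrands. The condition and its variants also underlie the recent anisotropic Michael-Simon inequalities \cite{dgpr, firester_tsiamis} and regularity theorems \cite{dft, derosa_tione}.

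These examples leave open whether Allard's theorem is available in a given normed space, or on a given Finsler manifold. Here one first has to choose a {\it definition of volume} \cite{alvarez_thompson}. The usual choices are the Busemann volume $\mu^b$, which is the Hausdorff measure of the norm, and the Holmes-Thompson volume $\mu^{ht}$. A third one is Ivanov's {\it inscribed Riemannian volume} $\mu^i$ \cite{ivanov08}, which replaces the unit ball of each tangent plane by its John ellipsoid. It is the area minimized by discs of least Reshetnyak energy in metric spaces \cite{lytchak_wenger}.

We decide the question for these three volumes in all dimensions $2\leq k\leq n-2$. Our main theorem is the positive answer for $\mu^i$. By a {\it Finsler manifold} we mean a smooth manifold with a (symmetric) norm on each tangent space, depending in a locally Lipschitz way on the base point. The norms need not be smooth or close to Euclidean ones. Since the integrand of $\mu^i$ need not be differentiable, the first variation is understood as a one-sided derivative (Definition \ref{def_first_variation}).

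\begin{MainTheorem}[Rectifiability] \label{mainthm_rect}
Let $M$ be an $n$-dimensional Finsler manifold and $1\leq k\leq n-1$. Let $W$ be a $k$-varifold on $M$ with locally bounded first variation with respect to $\mu^i$. Let $D$ be the set where its weight $\|W\|$ has positive upper $k$-density.
\begin{enumerate}
\item $\|W\|$ is absolutely continuous with respect to $\Hk$, and its restriction to $D$ is concentrated on a $k$-rectifiable set.
\item If the norms are strictly convex, then the restriction of $W$ to $D$ is a rectifiable varifold.
\end{enumerate}
\end{MainTheorem}

There is a dual statement, in which quotients replace subspaces. Let $V$ be a normed space with a volume form $\Omega$, and let $T$ be a $k$-dimensional subspace. The L\"owner ellipsoid of the quotient norm makes $V/T$ a Euclidean space. The {\it quotient area} of $a\in\Lambda^kT$ is $|\Omega(a\wedge b)|$, where $b\in\Lambda^{n-k}(V/T)$ has length one. For $k=n-1$, every positive even convex integrand arises in this way.

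\begin{Corollary} \label{cor_quotient}
In a normed space, Theorem \ref{mainthm_rect} also holds for the quotient area, provided that in part (2) the dual norm is assumed to be strictly convex instead of the norm itself.
\end{Corollary}

The proof uses that $\mu^i$ is a maximum of Euclidean areas over a convex set of quadratic forms. Our second theorem shows that this construction yields a large class of smooth integrands with the {\it uniform scalar atomic condition} of \cite{derosa_tione}.

\begin{MainTheorem}[Smooth integrands] \label{mainthm_smooth}
Let $\Q$ be a convex body with smooth boundary of positive curvature in the space of quadratic forms on $\R^n$, consisting of positive definite forms. Then for $1\leq k\leq n-1$ the integrand
\begin{equation} \label{eq_def_psi}
 \Psi_\Q(T):=\max_{q\in\Q}\sqrt{\det(q|_T)},\quad T\in G(n,k),
\end{equation}
is smooth and satisfies the uniform scalar atomic condition, hence the atomic condition. For every norm on $\R^n$, the integrand of $\mu^i$ is a uniform limit of such integrands.
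\end{MainTheorem}

\begin{Corollary} \label{cor_far}
For every $\kappa<(n/k)^{k/2}$ there is a smooth integrand $\Psi$ on $G(n,k)$ with the uniform scalar atomic condition such that
\begin{displaymath}
 \max (\Psi/\Phi)\geq\kappa\,\min(\Psi/\Phi)
\end{displaymath}
whenever $\Phi$ is the area integrand of a scalar product on $\R^n$.
\end{Corollary}

Our last theorem shows that the choice of volume in Theorem \ref{mainthm_rect} matters.

\begin{MainTheorem}[Counterexamples] \label{mainthm_counter}
Let $2\leq k\leq n-2$ and $\mu\in\{\mu^b,\mu^{ht}\}$. For all sufficiently large $p<\infty$, the $k$-dimensional integrand of $\mu$ in $\ell_p^n$ is of class $C^1$ and violates the atomic condition. There is a $\mu$-stationary $k$-varifold in $\ell_p^n$ which has positive density at every point of its support and is not rectifiable.
\end{MainTheorem}

\section{First variation and the atomic condition}
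\label{sec_background}

This section fixes notation and states the results which we use. For background we refer to \cite{alvarez_thompson, schneider_book, simon}.

Let $V=\R^n$ and let $G(n,k)$ be the Grassmannian of $k$-planes. The standard scalar product serves only as a reference. It defines the Hausdorff measure $\Hk$, the determinant in \eqref{eq_def_psi}, and a unit $k$-vector $\pm a_T$ for each $T\in G(n,k)$. We write $|T-S|$ for the Hilbert-Schmidt distance of the orthogonal projections onto $T$ and $S$.

A {\it $k$-density} is a continuous function $\psi$ on the simple $k$-vectors, positive away from zero, with $\psi(ta)=|t|\psi(a)$. Its {\it integrand} is $\Psi(T):=\psi(a_T)$.

Examples. Let $B$ be the unit ball of a norm on $V$, let $B^\circ\subset V^*$ be its polar, and let $\omega_k$ be the volume of the Euclidean unit $k$-ball.
\begin{enumerate}
\item The integrand of $\mu^b$ is $\omega_k/\vol(B\cap T)$.
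\item The integrand of $\mu^{ht}$ is $\vol((B\cap T)^\circ)/\omega_k$, where the polar is taken in $T^*$.
\item The integrand of $\mu^i$ is $\sqrt{\det g_T}$. Here $g_T$ is the scalar product on $T$ whose unit ball is the ellipsoid of maximal volume in $B\cap T$.
\end{enumerate}

\begin{Theorem}[John \cite{john48}] \label{thm_john}
There are finitely many $\eta_j\in(B\cap T)^\circ$ and $c_j>0$ such that $g_T=\sum c_j\eta_j^2$ and $\sum c_j=k$.
\end{Theorem}

All our statements about varifolds are local, so we work on an open set $U\subset V$. A $k$-varifold is a Radon measure $W$ on $U\times G(n,k)$, and its weight $\|W\|$ is its projection to $U$. The upper $k$-density of $\|W\|$ at $x$ is
\begin{displaymath}
 \limsup_{r\to0}\frac{\|W\|(\{y:|y-x|<r\})}{\omega_kr^k}.
\end{displaymath}
The varifold is {\it rectifiable} if $W=\theta\,\Hk|_R\otimes\delta_{T_xR}$ for a $k$-rectifiable set $R$ and a function $\theta\geq0$.

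\begin{Definition} \label{def_first_variation}
Let $\psi_x$, $x\in U$, be a continuous field of $k$-densities. For $X\in C_c^\infty(U,V)$ with flow $\phi_t$, set
\begin{displaymath}
 \delta W(X):=\limsup_{t\downarrow0}\frac1t\int\Big(\psi_{\phi_t(x)}\big(D\phi_t(x)a_T\big)-\psi_x(a_T)\Big)\,dW(x,T).
\end{displaymath}
We call $W$ stationary if $\delta W(X)\geq0$ for all $X$. We say that $W$ has locally bounded first variation if for each compact $K\subset U$ there is a constant $C$ such that $\delta W(X)\geq-C\|X\|_\infty$ for all $X$ supported in $K$.
\end{Definition}

For $C^1$-densities, $\delta W$ is linear and these are the usual notions. If $\psi$ is a $C^1$-density on $V$, the formula
\begin{equation} \label{eq_stress}
 \frac{d}{dt}\Big|_{t=0}\psi\big((I+tL)a_T\big)=\Psi(T)\tr(P_TL),\quad L\in\mathrm{End}(V),
\end{equation}
defines an endomorphism $P_T$. The left hand side vanishes if $L|_T=0$, and it equals $\Psi(T)\tr(L|_T)$ if $LT\subset T$. Hence $P_T$ is a projection onto $T$. The matrix called $B_\Psi(T)$ in \cite{derosa_tione} is $\Psi(T)P_T^t$, so the conditions of \cite{ddg, derosa_tione} take the following form.

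\begin{Definition}
Let $\Psi$ be the integrand of a $C^1$-density.
\begin{enumerate}
\item $\Psi$ satisfies the atomic condition if $\rank\int P_T\,d\lambda(T)\geq k$ for all probability measures $\lambda$ on $G(n,k)$, with equality only for Dirac measures.
\item $\Psi$ satisfies the uniform scalar atomic condition if there is $c>0$ such that $k-\tr(P_TP_S)\geq c|T-S|^2$ for all $T,S\in G(n,k)$.
\end{enumerate}
\end{Definition}

Since the integrand of $\mu^i$ need not be $C^1$, we cannot apply \cite{ddg}. We use instead the following theorem of Arroyo-Rabasa, De Philippis, Hirsch and Rindler.

\begin{Theorem}[\cite{adhr}, Prop.~3.1] \label{thm_adhr}
Let $\nu$ be a finite measure on $U$ and let $A:U\to\mathrm{End}(V)$ be a Borel map whose norm is bounded and bounded away from zero. Suppose that $\rank A\geq k$ holds $\nu$-almost everywhere and that
\begin{displaymath}
 \left|\int\tr(A\,DX)\,d\nu\right|\leq C\|X\|_\infty,\quad X\in C_c^\infty(U,V).
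\end{displaymath}
Then $\nu\ll\Hk$. The restriction of $\nu$ to the set where its upper $k$-density is positive is concentrated on a $k$-rectifiable set $R$, and $\im A(x)=T_xR$ for $\nu$-almost all $x\in R$.
\end{Theorem}

\section{The atomic condition for the inscribed Riemannian volume}
\label{sec_inscribed}

Let $\Q$ be a compact convex set of positive semidefinite quadratic forms on $V$ which contains a positive definite form. We use the same letter for a quadratic form and its symmetric bilinear form. Formula \eqref{eq_def_psi} defines the integrand of the density
\begin{displaymath}
 \psi_\Q(v_1\wedge\ldots\wedge v_k):=\max_{q\in\Q}\sqrt{\det\big(q(v_i,v_j)\big)}.
\end{displaymath}
It is a maximum of seminorms on $\Lambda^kV$, and in particular Lipschitz.

\begin{Definition}
A pair $(T,q)\in G(n,k)\times\Q$ is called optimal if the maximum in \eqref{eq_def_psi} is attained at $q$. In this case $q|_T$ is positive definite. The projection of the pair is
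\begin{displaymath}
 Pv:=\sum_{i=1}^kq(e_i,v)\,e_i,
\end{displaymath}
where $e_1,\ldots,e_k$ is any $q$-orthonormal basis of $T$. We denote by $\mathcal P$ the set of projections of all optimal pairs.
\end{Definition}

The optimal pairs form a compact set on which $P$ is continuous, so $\mathcal P$ is compact. Every $k$-plane is the image of some element of $\mathcal P$.

\begin{Lemma} \label{lem_derivative}
For $T\in G(n,k)$ and $L\in\mathrm{End}(V)$,
\begin{equation} \label{eq_derivative}
 \frac{d}{dt}\Big|_{t=0^+}\psi_\Q\big((I+tL)a_T\big)=\Psi_\Q(T)\max_{P\in\mathcal P,\ \im P=T}\tr(PL).
\end{equation}
\end{Lemma}

\proof
The function $\psi_\Q((I+tL)a_T)^2$ is the maximum of a compact family of polynomials in $t$. Its right derivative at $0$ is therefore the largest derivative among those polynomials which are maximal at $0$. For an optimal pair, the derivative is
\begin{displaymath}
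 2\Psi_\Q(T)^2\sum_iq(e_i,Le_i)=2\Psi_\Q(T)^2\tr(PL). \qedhere
\end{displaymath}
\endproof

The following inequality is the key step of the paper.

\begin{Proposition} \label{prop_trace}
Let $(T,q)$ and $(T',q')$ be optimal pairs with projections $P,P'$ and orthonormal bases $(e_i)$, $(e'_j)$. Then
\begin{equation} \label{eq_optimality}
 \sum_iq'(e_i)\leq k,\qquad\sum_jq(e'_j)\leq k,
\end{equation}
and
\begin{equation} \label{eq_trace}
 2\tr(PP')\leq\sum_i\big(q'(e_i)-q'(e_i-P'e_i)\big)+\sum_j\big(q(e'_j)-q(e'_j-Pe'_j)\big).
\end{equation}
In particular $\tr(PP')\leq k$.
\end{Proposition}

\proof
Since $\Q$ is convex, the function $s\mapsto\log\det\big(((1-s)q+sq')|_T\big)$ on $[0,1)$ is maximal at $s=0$. Its derivative there is $\sum_iq'(e_i)-k$. By symmetry, we obtain both inequalities in \eqref{eq_optimality}.

By the definition of $P$ and $P'$,
\begin{align*}
 2\tr(PP') & =2\sum_{i,j}q(e_i,e'_j)\,q'(e_i,e'_j)\\
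 & \leq\sum_{i,j}q'(e_i,e'_j)^2+\sum_{i,j}q(e_i,e'_j)^2\\
 & =\sum_iq'(P'e_i)+\sum_jq(Pe'_j).
\end{align*}
The vectors $Pv$ and $v-Pv$ are $q$-orthogonal, so $q(Pv)=q(v)-q(v-Pv)$. The same holds for $q'$ and $P'$, and \eqref{eq_trace} follows.
\endproof

We call $\mathcal P$ {\it strict} if $\tr(PP')=k$ with $P,P'\in\mathcal P$ implies $\im P=\im P'$. In the next proposition, the first part is the classical eigenvalue estimate for $2$-summing operators \cite{koenig}, adapted to our situation. The argument for the second part is that of De Rosa and Tione \cite{derosa_tione}.

\begin{Proposition} \label{prop_rank}
Let $\lambda$ be a probability measure on $\mathcal P$ and $A:=\int P\,d\lambda(P)$.
\begin{enumerate}
\item The complex eigenvalues $z_1,\ldots,z_n$ of $A$ satisfy $\sum|z_l|^2\leq k$, and $\rank A\geq k$.
\item If $\mathcal P$ is strict and $\rank A=k$, then $\im P=\im A$ for $\lambda$-almost all $P$.
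\end{enumerate}
\end{Proposition}

\proof
By Carath\'eodory's theorem, $A$ is a finite convex combination $\sum_\alpha\lambda_\alpha P_\alpha$ of projections of optimal pairs $(T_\alpha,q_\alpha)$. Let $(e_i^\alpha)_i$ be the corresponding orthonormal bases. Then $A=\sum_{\alpha,i}v_{\alpha i}\otimes\xi_{\alpha i}$ with
\begin{displaymath}
 v_{\alpha i}:=\sqrt{\lambda_\alpha}\,e_i^\alpha,\qquad\xi_{\alpha i}:=\sqrt{\lambda_\alpha}\,q_\alpha(e_i^\alpha,\cdot).
\end{displaymath}
Hence $A$ has the same non-zero eigenvalues, with multiplicities, as the matrix with entries $\xi_{\alpha i}(v_{\beta j})$. Schur's inequality and \eqref{eq_optimality} yield
\begin{displaymath}
 \sum_l|z_l|^2\leq\sum_{\alpha,\beta}\lambda_\alpha\lambda_\beta\sum_{i,j}q_\alpha(e_i^\alpha,e_j^\beta)^2\leq\sum_{\alpha,\beta}\lambda_\alpha\lambda_\beta\sum_jq_\alpha(e_j^\beta)\leq k.
\end{displaymath}
If $r$ is the number of non-zero eigenvalues, then $k=\tr A\leq\sqrt{rk}$. Thus $\rank A\geq r\geq k$.

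If $\rank A=k$, choose $P'\in\mathcal P$ with $\im P'=\im A$. Then $P'A=A$, hence $\int\tr(PP')\,d\lambda(P)=\tr A=k$. By Proposition \ref{prop_trace}, $\tr(PP')=k$ for almost all $P$. Strictness gives the second statement.
\endproof

We now apply this to a norm. Extending John's decomposition by the Hahn-Banach theorem, as we do below, is a standard way to prove the Kadec-Snobar theorem \cite{kadec_snobar}. It is also behind Ivanov's proof that $\mu^i$ is convex \cite{ivanov08}.

\begin{Proposition} \label{prop_john}
Let $B$ be the unit ball of a norm on $V$ and
\begin{displaymath}
 \Q_B:=k\conv\{\xi^2:\xi\in B^\circ\}.
\end{displaymath}
Then $\Psi_{\Q_B}$ is the integrand of $\mu^i$. If $B$ is strictly convex, then the associated set $\mathcal P$ is strict.
\end{Proposition}

\proof
For $\xi\in V^*$, let $|\xi|_T$ be the norm of $\xi|_T$ with respect to $g_T$. If $\xi\in B^\circ$, then $|\xi|_T\leq1$, because the unit ball of $g_T$ lies in $B$. Thus for $q\in\Q_B$ the trace of $q|_T$ with respect to $g_T$ is at most $k$. The inequality of arithmetic and geometric means gives $\det(q|_T)\leq\det g_T$, with equality only if $q|_T=g_T$. Extending the functionals $\eta_j$ of Theorem \ref{thm_john} to elements of $B^\circ$, we find $q\in\Q_B$ with $q|_T=g_T$. This proves the first claim and shows that $(T,q)$ is optimal if and only if $q|_T=g_T$.

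Let $B$ be strictly convex, and let $(T,q),(T',q')$ be optimal pairs with $\tr(PP')=k$. Write $q'=\sum_lc_l\xi_l^2$ with $\xi_l\in B^\circ$, $c_l>0$ and $\sum c_l=k$. By \eqref{eq_trace}, equality holds in \eqref{eq_optimality}, so
\begin{displaymath}
 \sum_lc_l|\xi_l|_T^2=\sum_iq'(e_i)=k.
\end{displaymath}
Since $q'|_{T'}=g_{T'}$, we also have $\sum_lc_l|\xi_l|_{T'}^2=k$. Hence $|\xi_l|_T=|\xi_l|_{T'}=1$ for all $l$.

Let $x_l\in T$ and $x'_l\in T'$ represent $\xi_l$ with respect to $g_T$ and $g_{T'}$. Both vectors lie in $B$, and $\xi_l(x_l)=\xi_l(x'_l)=1$. By strict convexity, $x_l=x'_l$. The vectors $x'_l$ span $T'$, since $\sum c_l\xi_l^2$ is positive definite on $T'$. It follows that $T'\subset T$, hence $T'=T$.
\endproof

\proof[Proof of Theorem \ref{mainthm_rect}]
It is enough to prove the statements on an open ball $U$ whose closure lies in a chart. Let $B_x$ be the unit ball at $x\in\bar U$. Let $\psi_x,\Psi_x,\mathcal P_x$ be the objects associated with $\Q_{B_x}$. By Proposition \ref{prop_john}, $\psi_x$ is the density of $\mu^i$.

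The Lipschitz assumption gives $B_y^\circ\subset(1+C_0|x-y|)B_x^\circ$, and therefore
\begin{equation} \label{eq_lipschitz}
 \psi_y\leq(1+C_0|x-y|)^k\psi_x,\quad x,y\in\bar U.
\end{equation}
The set $\Q_{B_x}$ and the integrand $\Psi_x$ depend continuously on $x$. Thus limits of optimal pairs are optimal, and
\begin{displaymath}
 E:=\{(x,P):x\in\bar U,\ P\in\mathcal P_x\}
\end{displaymath}
is compact. Let $W'$ be the finite measure $\Psi_x(T)\,dW(x,T)$ on $U\times G(n,k)$.

For $X\in C_c^\infty(U,V)$ we have $|\phi_t(x)-x|\leq t\|X\|_\infty$ and $D\phi_t=I+t\,DX+O(t^2)$. By \eqref{eq_lipschitz}, Lemma \ref{lem_derivative} and dominated convergence,
\begin{displaymath}
 \delta W(X)\leq C_1\|X\|_\infty+\int\max_{P\in\mathcal P_x,\ \im P=T}\tr\big(P\,DX(x)\big)\,dW'(x,T),
\end{displaymath}
where $C_1$ does not depend on $X$. Since $W$ has locally bounded first variation, there is a constant $C$ such that
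\begin{equation} \label{eq_sublinear}
 C\|X\|_\infty+\int\max_{P\in\mathcal P_x,\ \im P=T}\tr\big(P\,DX(x)\big)\,dW'(x,T)\geq0
\end{equation}
for all $X\in C_c^\infty(U,V)$.

We next remove the maximum. Let $\Lambda$ be the set of positive measures on $E$ whose image under $(x,P)\mapsto(x,\im P)$ is $W'$. It is convex and weak-$*$ compact. Choosing a maximizing $P$ as a Borel function of $(x,T)$, we see that $\Lambda$ is non-empty and that the integral in \eqref{eq_sublinear} equals $\max_{\lambda\in\Lambda}\int\tr(P\,DX)\,d\lambda$. Consider the distributions
\begin{displaymath}
 X\mapsto\int_E\tr(P\,DX)\,d\lambda+\int_{\bar U}\langle X,d\sigma\rangle,
\end{displaymath}
where $\lambda\in\Lambda$ and $\sigma$ is a $V^*$-valued measure of total variation at most $C$. They form a convex, weak-$*$ compact set whose support function is the left hand side of \eqref{eq_sublinear}. By the separation theorem, this set contains $0$. Hence there is $\lambda\in\Lambda$ with
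\begin{equation} \label{eq_linear}
 \left|\int_E\tr(P\,DX)\,d\lambda\right|\leq C\|X\|_\infty,\quad X\in C_c^\infty(U,V).
\end{equation}

Disintegrate $\lambda=\nu\otimes\lambda_x$, where $\lambda_x$ is a probability measure on $\mathcal P_x$ and $\nu$ is the weight of $W'$. Then $\nu$ lies between two positive multiples of $\|W\|$. Set
\begin{displaymath}
 A(x):=\int P\,d\lambda_x(P).
\end{displaymath}
This map is bounded, and it is bounded away from zero because $\tr A=k$. By Proposition \ref{prop_rank}, $\rank A\geq k$. In view of \eqref{eq_linear}, Theorem \ref{thm_adhr} applies and proves the first statement.

The same theorem gives $\im A(x)=T_xR$ for $\|W\|$-almost all $x\in D\cap U$, where $R$ is the rectifiable set just obtained. If the norms are strictly convex, each $\mathcal P_x$ is strict by Proposition \ref{prop_john}. By Proposition \ref{prop_rank}, $\im P=T_xR$ for $\lambda_x$-almost all $P$. Therefore $T=T_xR$ for $W$-almost all $(x,T)$ with $x\in D\cap U$, which is the second statement.
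\endproof

\proof[Proof of Corollary \ref{cor_quotient}]
We pass from the quotient to the annihilator, as Bernig \cite{bernig14} does for quotients by lines. The dual of $V/T$ is the annihilator $T^\perp\subset V^*$ with unit ball $B^\circ\cap T^\perp$, and the polar of a L\"owner ellipsoid is the John ellipsoid of the polar body. Hence the quotient area is
\begin{displaymath}
 \tilde\psi(a)=\psi^*(i_a\Omega),
\end{displaymath}
where $i_a\Omega:=\Omega(a\wedge\cdot)\in\Lambda^{n-k}T^\perp$ and $\psi^*$ is the $(n-k)$-density of $\mu^i$ on $V^*$.

Let $\mathcal P^*$ be the set of projections associated with $\psi^*$, and put
\begin{displaymath}
 \tilde{\mathcal P}:=\{I-Q^t:Q\in\mathcal P^*\}.
\end{displaymath}
If $\im Q=T^\perp$, then $I-Q^t$ is a projection onto $T$. For invertible $J$ we have $i_{Ja}\Omega=(\det J)\,(J^{-1})^t\,i_a\Omega$. Thus \eqref{eq_derivative} holds for $\tilde\psi$ and $\tilde{\mathcal P}$.

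By Proposition \ref{prop_rank}, an average of elements of $\mathcal P^*$ has the eigenvalue $1$ with multiplicity at most $n-k$. Every average of elements of $\tilde{\mathcal P}$ therefore has rank at least $k$. Finally,
\begin{displaymath}
 k-\tr\big((I-Q^t)(I-Q'^t)\big)=(n-k)-\tr(QQ')\geq0.
\end{displaymath}
If the dual norm is strictly convex, equality forces $\im Q=\im Q'$, so the second part of Proposition \ref{prop_rank} holds for $\tilde{\mathcal P}$. The proof of Theorem \ref{mainthm_rect} now applies with $\mathcal P_x=\tilde{\mathcal P}$.
\endproof

\proof[Proof of Theorem \ref{mainthm_smooth}]
For fixed $T$, the function $h_T(q):=\log\det(q|_T)$ is smooth and concave near $\Q$ and has no critical point. Its maximizers in $\Q$ form a convex subset of $\partial\Q$, hence a single point $q_T$. The Hessian of $h_T|_{\partial\Q}$ at $q_T$ is the restriction of $D^2h_T$ minus $|\nabla h_T|$ times the second fundamental form of $\partial\Q$, so it is negative definite. By uniqueness and the implicit function theorem, $q_T$ depends smoothly on $T$. Thus $\Psi_\Q$ is smooth. By Lemma \ref{lem_derivative}, the projection $P_T$ of \eqref{eq_stress} is the projection of the pair $(T,q_T)$.

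Choose $m_1,m_2>0$ with $m_1|v|^2\leq q(v)\leq m_2|v|^2$ for all $q\in\Q$. In Proposition \ref{prop_trace}, we may take the basis $(e_i)$ to be orthogonal for the reference scalar product as well. Since $|e_i|^2\geq1/m_2$,
\begin{displaymath}
 \sum_iq'(e_i-P'e_i)\geq\frac{m_1}{m_2}\sum_i\dist\left(\frac{e_i}{|e_i|},T'\right)^2=\frac{m_1}{2m_2}|T-T'|^2.
\end{displaymath}
The same bound holds with the two pairs exchanged. Now \eqref{eq_optimality} and \eqref{eq_trace} give
\begin{displaymath}
 k-\tr(P_TP_{T'})\geq\frac{m_1}{2m_2}|T-T'|^2.
\end{displaymath}
This is the uniform scalar atomic condition. The atomic condition follows from Proposition \ref{prop_rank}.

Given a norm, the compact convex set $\Q_B+\varepsilon|\cdot|^2$ lies in the open cone of positive definite forms. Within this cone, it is a Hausdorff limit of convex bodies with smooth boundary of positive curvature (\cite{schneider_book}, Section 3.4). Hausdorff convergence of $\Q$ implies uniform convergence of $\Psi_\Q$. Letting $\varepsilon\to0$ and using Proposition \ref{prop_john}, we obtain the last statement.
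\endproof

\proof[Proof of Corollary \ref{cor_far}]
By Theorem \ref{mainthm_smooth}, it suffices to prove the inequality with $\kappa=(n/k)^{k/2}$ for the integrand $\Psi$ of $\mu^i$ in $\ell_\infty^n$.

On coordinate planes, $\Psi=1$. By the Schur-Horn theorem, there is a plane $T_0$ whose orthogonal projection has all diagonal entries equal to $k/n$. Every $\xi\in B^\circ$ has Euclidean norm at most $\sqrt{k/n}$ on $T_0$. Hence $\tr(q|_{T_0})\leq k^2/n$ for $q\in\Q_B$, and $\Psi(T_0)\leq(k/n)^{k/2}$.

Suppose that $c_1\Psi\leq\Phi\leq c_2\Psi$. The function $\Phi^2$ is a quadratic form in $a_T$. Averaging it over all signed permutations of the coordinates removes the off-diagonal entries and makes the diagonal ones equal, so the average is a constant $c^2$. Since $\Psi$ is invariant, $c_1\Psi\leq c\leq c_2\Psi$. It follows that $c_2/c_1\geq(n/k)^{k/2}$.
\endproof

\section{The atomic condition for the Busemann and Holmes-Thompson volumes}
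\label{sec_counter}

The counterexamples come from a linear projection onto a plane which increases area. The existence of area non-increasing projections was studied by Busemann and Straus \cite{busemann_straus}. For the failure of convexity of $\mu^{ht}$ in dimension four, see Burago and Ivanov \cite{burago_ivanov}.

\proof[Proof of Theorem \ref{mainthm_counter}]
Write $V=Y\oplus Z$ with $Y=\C\oplus\R^{k-2}$ and $Z=\C\oplus\R^{n-k-2}$. For $(y,u)\in Y$ and $(z,w)\in Z$, put
\begin{displaymath}
 \zeta_1:=e^{i\pi/8}(y+iz),\qquad\zeta_2:=e^{-i\pi/8}(y-iz).
\end{displaymath}
We identify $V$ with $\ell_p^n$, using as coordinates the real and imaginary parts of $\zeta_1,\zeta_2$ and the entries of $u,w$. The map
\begin{displaymath}
 \tau(y,u,z,w):=(e^{i\pi/4}y,\,u,\,-e^{i\pi/4}z,\,-w)
\end{displaymath}
sends $(\zeta_1,\zeta_2,u,w)$ to $(i\zeta_2,\zeta_1,u,-w)$. It is therefore an isometry for every $p$.

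Let $\psi$ be the $k$-density of $\mu$ in $\ell_p^n$. For $N\in\mathrm{Hom}(Y,Z)$, let $J_N:Y\to V$ be the map $v\mapsto v+Nv$, and set
\begin{displaymath}
 f_p(N):=\psi(J_Na_Y).
\end{displaymath}
With $K_N:=J_N^{-1}(B)\subset Y$, this equals $\omega_k/\vol K_N$ for $\mu^b$ and $\vol K_N^\circ/\omega_k$ for $\mu^{ht}$.

For $1<p<\infty$, the density $\psi$ is of class $C^1$. Indeed, let $J:\R^k\to V$ be injective and $K:=J^{-1}(B)$. Then $\vol K=\frac1k\int_{S^{k-1}}\|J\theta\|_p^{-k}\,d\theta$ is $C^1$ in $J$. The support function of $K^\circ$ is $\theta\mapsto\|J\theta\|_p$. By Aleksandrov's variational formula (\cite{schneider_book}, Section 7.5), the derivative of $\vol K^\circ$ is the integral of the derivative of this function against the surface area measure of $K^\circ$. This integral is continuous in $J$.

Consider first $p=\infty$. The body $K_0$ is the product of the cube $[-1,1]^{k-2}$ with a regular octagon of inradius $1$. The octagon has area $8\sqrt2-8$, and its polar has area $2\sqrt2$. On the graph of $N_0(y,u):=(\tan(\pi/8)\,y,0)$ we have
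\begin{displaymath}
 \zeta_1=\frac{e^{i\pi/4}y}{\cos(\pi/8)},\qquad\zeta_2=-i\zeta_1.
\end{displaymath}
Thus $K_{N_0}$ is the product of the same cube with a square of side $2\cos(\pi/8)$. The square has area $2+\sqrt2$, and its polar has area $8-4\sqrt2$. For such products, $\vol K$ is proportional to the area of the planar factor, and $\vol K^\circ$ is proportional to the area of its polar. Since
\begin{displaymath}
 2+\sqrt2>8\sqrt2-8,\qquad8-4\sqrt2<2\sqrt2,
\end{displaymath}
we get $f_\infty(N_0)<f_\infty(0)$ for both volumes. By continuity, $f_p(N_0)<f_p(0)$ for all large $p$. We fix such a $p<\infty$.

Since $f_p(N)\to\infty$ as $N\to\infty$, the function $f_p$ has a minimum point $N_1$, and $N_1\neq0$. The isometry $\tau$ preserves $Y$, $Z$ and the volume on $Y$. Hence $N_2:=\tau|_Z\circ N_1\circ(\tau|_Y)^{-1}$ is a minimum point too. The maps $\tau|_Y$ and $\tau|_Z$ have no complex eigenvalue in common, so $N_2\neq N_1$.

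Let $T_j$ be the graph of $N_j$, and let $\pi:V\to Y$ be the projection along $Z$. For $L\in\mathrm{End}(V)$ and small $t$, the plane $(I+tL)T_j$ is the graph of a map $N_j(t)$, and
\begin{displaymath}
 \psi\big((I+tL)J_{N_j}a_Y\big)=\det(I_Y+t\,\pi LJ_{N_j})\,f_p(N_j(t)).
\end{displaymath}
As $N_j$ is a critical point of $f_p$, the derivative at $t=0$ is $f_p(N_j)\tr(J_{N_j}\pi L)$. Comparing with \eqref{eq_stress}, we find $P_{T_j}=J_{N_j}\pi$. Therefore
\begin{displaymath}
 \bar P:=\tfrac12(P_{T_1}+P_{T_2})=J_{(N_1+N_2)/2}\,\pi
\end{displaymath}
is a projection onto a $k$-plane $S$. Since $T_1\neq T_2$, the atomic condition fails.

Following \cite{ddg}, consider the varifold
\begin{displaymath}
 W:=\Hk|_S\otimes\left(\frac{\delta_{T_1}}{\Psi(T_1)}+\frac{\delta_{T_2}}{\Psi(T_2)}\right).
\end{displaymath}
It has constant positive density on $S$ and is not rectifiable. For every $X\in C_c^\infty(V,V)$,
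\begin{displaymath}
 \delta W(X)=2\int_S\tr(\bar P\,DX)\,d\Hk=2\int_S\operatorname{div}_S(\bar PX)\,d\Hk=0,
\end{displaymath}
so $W$ is stationary.
\endproof

\begin{thebibliography}{99}

\bibitem{allard72}
W.~K. Allard.
\newblock On the first variation of a varifold.
\newblock {\em Ann. of Math. (2)}, 95:417--491, 1972.

\bibitem{allard74}
W.~K. Allard.
\newblock A characterization of the area integrand.
\newblock In {\em Symposia Mathematica, Vol. XIV}, pages 429--444. Academic Press, London, 1974.

\bibitem{alvarez_thompson}
J.~C. {\'A}lvarez~Paiva and A.~C. Thompson.
\newblock Volumes on normed and {F}insler spaces.
\newblock In {\em A sampler of {R}iemann-{F}insler geometry}, pages 1--48. Cambridge Univ. Press, Cambridge, 2004.

\bibitem{adhr}
A.~Arroyo-Rabasa, G.~De~Philippis, J.~Hirsch and F.~Rindler.
\newblock Dimensional estimates and rectifiability for measures satisfying linear {PDE} constraints.
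\newblock {\em Geom. Funct. Anal.}, 29:639--658, 2019.

\bibitem{bernig14}
A.~Bernig.
\newblock The isoperimetrix in the dual {B}runn-{M}inkowski theory.
\newblock {\em Adv. Math.}, 254:1--14, 2014.

\bibitem{burago_ivanov}
D.~Burago and S.~Ivanov.
\newblock On asymptotic volume of {F}insler tori, minimal surfaces in normed spaces, and symplectic filling volume.
\newblock {\em Ann. of Math. (2)}, 156:891--914, 2002.

\bibitem{busemann_straus}
H.~Busemann and E.~G. Straus.
\newblock Area and normality.
\newblock {\em Pacific J. Math.}, 10:35--72, 1960.

\bibitem{ddg}
G.~De~Philippis, A.~De~Rosa and F.~Ghiraldin.
\newblock Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies.
\newblock {\em Comm. Pure Appl. Math.}, 71:1123--1148, 2018.

\bibitem{dgpr}
G.~De~Philippis, L.~Gennaioli, A.~Pigati and F.~Rindler.
\newblock Scale-invariant bounds on thin sets for measures satisfying a first-order {PDE} and the anisotropic {M}ichael-{S}imon inequality.
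\newblock Preprint arXiv:2609.34573.

\bibitem{derosa_lectures}
A.~De~Rosa.
\newblock Lectures on existence and regularity of anisotropic minimal surfaces.
\newblock Preprint arXiv:2608.10275.

\bibitem{dft}
A.~De~Rosa, B.~Firester and R.~Tsiamis.
\newblock Regularity of varifolds with bounded anisotropic first variation.
\newblock Preprint arXiv:2609.20459.

\bibitem{derosa_tione}
A.~De~Rosa and R.~Tione.
\newblock Regularity for graphs with bounded anisotropic mean curvature.
\newblock {\em Invent. Math.}, 230:463--507, 2022.

\bibitem{firester_tsiamis}
B.~Firester and R.~Tsiamis.
\newblock The anisotropic {M}ichael-{S}imon inequality.
\newblock Preprint arXiv:2608.31164.

\bibitem{ivanov08}
S.~V. Ivanov.
\newblock Volumes and areas of {L}ipschitz metrics.
\newblock {\em Algebra i Analiz}, 20(3):74--111, 2008.

\bibitem{jkl}
J.~Jakimiuk, S.~Kolasi\'nski and M.~Le\'sniak.
\newblock Geometry of the atomic condition.
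\newblock Preprint arXiv:2607.22782.

\bibitem{john48}
F.~John.
\newblock Extremum problems with inequalities as subsidiary conditions.
\newblock In {\em Studies and Essays Presented to R. Courant on his 60th Birthday}, pages 187--204. Interscience, New York, 1948.

\bibitem{kadec_snobar}
M.~I. Kadec and M.~G. Snobar.
\newblock Certain functionals on the {M}inkowski compactum.
\newblock {\em Mat. Zametki}, 10:453--457, 1971.

\bibitem{koenig}
H.~K\"onig.
\newblock {\em Eigenvalue distribution of compact operators}.
\newblock Birkh\"auser, Basel, 1986.

\bibitem{lytchak_wenger}
A.~Lytchak and S.~Wenger.
\newblock Energy and area minimizers in metric spaces.
\newblock {\em Adv. Calc. Var.}, 10:407--421, 2017.

\bibitem{schneider_book}
R.~Schneider.
\newblock {\em Convex bodies: the {B}runn-{M}inkowski theory}.
\newblock Cambridge University Press, Cambridge, second edition, 2014.

\bibitem{simon}
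L.~Simon.
\newblock {\em Lectures on geometric measure theory}.
\newblock Australian National University, Canberra, 1983.

\end{thebibliography}
\end{document}
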